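\documentclass[11pt]{article}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem{assumption}{Assumption}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\rmd}{\mathrm{d}}
\newcommand{\rme}{\mathrm{e}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Tg}{T_{\mathrm{gel}}}
\newcommand{\eps}{\varepsilon}

\title{An H-theorem for Smoluchowski's coagulation equation\\ and the rigidity of the mass flux}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove an H-theorem for Smoluchowski's coagulation equation with an arbitrary product kernel $2k(x)k(y)$. The entropy $\int k^{-2/3}f^{1/3}\,\rmd x$ is nondecreasing, and its production vanishes on the constant flux solution. This follows from a sharp convolution inequality on the half line, which we obtain from an explicit calibration. We then use the entropy to determine how mass leaves the system for the gelling kernels $2(xy)^{\gamma/2}$, in the whole range $1<\gamma<2$ and for all measure solutions with finite number and mass. The total mass $M$ is absolutely continuous, and $M'<0$ almost everywhere after gelation. At almost every time, the rescaled distribution of large clusters converges to the exact power law with the universal amplitude $(-M'/4\pi)^{1/2}$. Thus the flux has no singular part in time, and the spectrum has no persistent oscillation in size.
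\end{abstract}

\tableofcontents

\section{Introduction}

Smoluchowski's coagulation equation
\begin{equation}\label{eq:smol}
\partial_t f_t(x)=\frac12\int_0^x K(x-y,y)f_t(x-y)f_t(y)\,\rmd y-\int_0^\infty K(x,y)f_t(x)f_t(y)\,\rmd y
\end{equation}
governs the density $f_t(x)$ of clusters of size $x>0$ that merge in pairs at rate $K$. Every merger preserves mass, yet $M(t)=\int xf_t(x)\,\rmd x$ need not be constant, since mass can cross either end of the size axis. For kernels of homogeneity $\gamma<1$, Ferreira and Vuoksenmaa \cite{FV} constructed solutions that are fed through $x=0$. For $\gamma>1$, mass escapes to $x=\infty$ in finite time, which is called gelation \cite{Jeon,EMP}.

In both cases, a flux $J$ is expected to impose the \emph{Kolmogorov spectrum}
\begin{equation}\label{eq:KZ}
f(x)\simeq c_K\sqrt{J}\,x^{-\frac{3+\gamma}{2}}
\end{equation}
near the open end, with $c_K$ depending only on the kernel. In \cite{FV}, this power law is shown to be an upper bound on average, and it is identified as the long time limit for the constant kernel and zero initial data. Bounds of the right order cannot give \eqref{eq:KZ} by themselves. There are kernels with stationary solutions that carry a constant flux and oscillate forever in $\log x$ around the power law \cite{FLNV}. In a time-dependent problem, the flux might also concentrate on smaller and smaller sets of times as it moves through the scales. One needs a mechanism that damps both effects.

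The classical test case is the kernel $(xy)^{\gamma/2}$ with $1<\gamma<2$. Hendriks, Ernst and Ziff \cite{HEZ} predicted \eqref{eq:KZ} after gelation, with $J=-M'(t)$, and gave a special solution of this form. Escobedo, Mischler and Perthame \cite{EMP} proved time-integrated upper and lower bounds that agree with the exponent. Escobedo and Vel\'azquez \cite{EV} constructed classical solutions with the behaviour \eqref{eq:KZ}, for short times and for initial data that already have it. For the solvable kernel $xy$, post-gelation solutions can be computed \cite{NZ}.

In this article we find a damping mechanism for all product kernels $K=2k(x)k(y)$. It is an entropy,
\begin{equation}\label{eq:H}
H(f)=\int_0^\infty k(x)^{-2/3}f(x)^{1/3}\,\rmd x .
\end{equation}
Monotone functionals for \eqref{eq:smol} have been used before, such as moments, $L^p$ norms, and Lyapunov functionals for the constant kernel; see \cite{BLL,LM}. What distinguishes \eqref{eq:H} is that its monotonicity is saturated by the Kolmogorov spectrum $kf\propto x^{-3/2}$. There, the first variation of $H$ is a multiple of the mass.

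The entropy controls the cascade as follows. A cascade with mass flux $J$ carries an entropy flux of order $J^{2/3}$. By the H-theorem, the entropy flux can only grow towards larger sizes. By concavity, its time integral is bounded in terms of the transported mass. Hence the production is summable over the scales, which forces the exact power law. A flux concentrated on a null set of times would carry no entropy, so it is excluded as well. This gives the prediction of \cite{HEZ}, with its constant, for arbitrary solutions, in the sense of measures and at almost every time.

The inequality behind the H-theorem is proved by the classical method of calibrations. The change of variables in the proof is in the spirit of Barthe's transport proof of Young's inequality \cite{Barthe}. Its closest relative in coagulation theory is the inequality of Aizenman and Bak \cite{AB}, whose extremals are exponentials. Our upper bounds are local versions of those in \cite{Jeon,EMP}, and our regularization estimate follows the idea of Nash \cite{Nash}.

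The results have three limitations. The product structure is essential. We do not prove pointwise asymptotics in $x$. Finally, although the H-theorem holds at every homogeneity, we apply it here only to the flux at infinity.

\section{Main results}

\subsection{Notation}

We write $\R_*=(0,\infty)$ and extend functions on $\R_*$ by zero. The constants $C$ and $\eps$ are positive and may change from line to line. We use the conventions $u/0=\infty$ for $u>0$, $0/0=0$ and $0\cdot\infty=0$.

\subsection{Definition and main results}

\begin{definition}\label{def:sol}
Let $K(x,y)=2k(x)k(y)$ with $k\colon\R_*\to\R_*$ measurable. A \emph{solution} of \eqref{eq:smol} is a measurable family $(f_t)_{t\ge0}$ of positive measures on $\R_*$ such that, with $g_t=kf_t$, the function $f_t(\R_*)+g_t(\R_*)$ is locally bounded and
\begin{equation}\label{eq:weak}
f_t=f_0+\int_0^t\big(g_s*g_s-2g_s(\R_*)\,g_s\big)\,\rmd s,\qquad t\ge0 .
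\end{equation}
\end{definition}

\begin{theorem}[H-theorem]\label{thm:H}
If $g\ge0$ and both $g$ and $g^{1/3}$ are integrable on $\R_*$, then
\begin{equation}\label{ineq:conv}
\int_0^\infty\frac{g*g}{g^{2/3}}\,\rmd x\ \ge\ 2\int_0^\infty g\,\rmd x\int_0^\infty g^{1/3}\,\rmd x .
\end{equation}
Consequently, if a solution has densities and $\int_0^T\!\int g_t^{1/3}\,\rmd x\,\rmd t<\infty$, then $H(f_t)$ is nondecreasing on $[0,T]$.
\end{theorem}

The constant $2$ is optimal, as $g=x^{\eps-1}\rme^{-x}$ shows when $\eps\to0$. In the gelling case, the integrability condition fails after gelation because entropy leaves at infinity. Proposition \ref{prop:entropy} accounts for this loss and applies to measures.

\begin{assumption}\label{ass}
We have $k(x)=x^\omega$ with $\frac12<\omega<1$, and $f$ is a solution with $M(0)<\infty$, where $M(t)=\int xf_t(\rmd x)$. We put $\gamma=2\omega$, $\kappa=\gamma-1\in(0,1)$ and $\Tg=\inf\{t:M(t)<M(0)\}$.
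\end{assumption}

The discrete equation is included, by taking measures on $\mathbb N$. For the existence of solutions and the finiteness of $\Tg$, see \cite{BLL,EMP,Jeon}. We use neither a particular construction nor uniqueness.

\begin{theorem}[Absolute continuity of the flux]\label{thm:ac}
Under Assumption \ref{ass}, $M$ is absolutely continuous on $[0,\infty)$, and $M'(t)<0$ for almost every $t>\Tg$.
\end{theorem}

\begin{theorem}[Rigidity of the cascade]\label{thm:KZ}
Under Assumption \ref{ass}, for almost every $t>0$ and all $\varphi\in C_c(\R_*)$,
\begin{equation}\label{eq:law}
\lim_{L\to\infty}L^{\frac{1+\gamma}{2}}\int\varphi\Big(\frac xL\Big)f_t(\rmd x)=\sqrt{\frac{-M'(t)}{4\pi}}\int_0^\infty\varphi(x)\,x^{-\frac{3+\gamma}{2}}\,\rmd x .
\end{equation}
Moreover, $L^{\frac{\gamma-1}{2}}\int_{(L,\infty)}xf_t(\rmd x)\to\frac1{\gamma-1}\sqrt{-M'(t)/\pi}$.
\end{theorem}

Theorem \ref{thm:H} is proved in Section \ref{sec:H}, Theorem \ref{thm:ac} in Section \ref{sec:flux}, and Theorem \ref{thm:KZ} in Section \ref{sec:KZ}.

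\section{The H-theorem}\label{sec:H}

Let $w=g^{1/3}$ and $\tau(x)=\int_0^xw$. To a pair of sizes we attach the triple
\[
(a,b,c)=(\tau(x),\tau(y),\tau(x+y)).
\]
If $g\propto x^{-3/2}$, then $a^2+b^2=c^2$. We share the gain term of each pair between $x$ and $y$, with a weight $\lambda(a,b,c)$. We then bound each share from below by the derivative of a function $\Phi(a,b,c)$.

\subsection{The calibration}

For $0\le a,b\le c$ with $a>0$, put
\[
r=\sqrt{a^2+b^2},\qquad s=\frac{a^2}{r^2},\qquad e=\frac cr-1,\qquad P=\Big(1-\frac{4(3-2s)}{3s}\,e\Big)_+ ,
\]
and define
\begin{align*}
\Phi_1&=as\,P^{3/2}, & \lambda_1&=s^2(3-2s)P^{1/2}(1+B_1e)^3, & B_1&=\frac{30-28s}{9(3-2s)},\\
\Phi_2&=as-2a(3-2s)e, & \lambda_2&=s^2(3-2s)(1+B_2e)^3, & B_2&=\frac{2(1-s)(2s-1)}{s(3-2s)}.
\end{align*}
If $a<b$, we set $\Phi=\Phi_1$ and $\lambda=\lambda_1$. If $a\ge b$, we set
\[
\Phi=\max\{\Phi_2,\,3a-2c,\,0\},\qquad
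\lambda=\min\Big\{1-\lambda_1(b,a,c),\ \tfrac12+10\big(s-\tfrac12\big)\mathbf 1_{\{c\le2r\}}\Big\}.
\]
A branch of the maximum is \emph{active} where it equals $\Phi$. By $\Phi_a,\Phi_c$ we mean the partial derivatives of the first active branch. At $a=0$, we set $\Phi,\Phi_a,\Phi_c,\lambda$ and $\lambda_1$ equal to zero. Finally, for $u,v\ge0$, let
\begin{equation}\label{eq:pi}
\pi(a,b,c;u,v)=\lambda\,\frac{u^3}{v^2}-\Phi_au-\Phi_cv .
\end{equation}

\begin{lemma}\label{lem:cal}
The following statements hold.
\begin{itemize}
\item[(i)] For fixed $b$, $\Phi$ is Lipschitz in $(a,c)$ on each of $\{a<b\}$ and $\{a\ge b\}$, with $0\le\Phi_a\le C$ and $-C\le\Phi_c\le0$. It does not jump upwards when $a$ reaches $b$ from below.
\item[(ii)] $0\le\lambda\le1$ and $\pi\ge0$.
\item[(iii)] There is $C_0$ such that, if $a\le a'\le a+d$, $b\le b'\le b+d$ and $a',b'\le c$, then
\[
\lambda(a',b,c)+\lambda(b',a,c)\le1+C_0\,\frac{\min(a,b)+d}{c}\sqrt{\frac dc}.
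\]
\item[(iv)] Let $\mathcal W=\{b<a<1.1\,b\}$. On each compact subset of $\mathcal W\cap\{e\ne0\}$, we have $\pi\ge\eps u^3/v^2$. Near each point of $\mathcal W\cap\{e=0\}$, we have $\pi\ge\eps(u-\rho v)^2/v$, where $\rho(a,b,c)$ is continuous and equals $c/a$ when $e=0$.
\end{itemize}
\end{lemma}

\begin{proof}
\emph{Step 1: derivatives.} Since $a\,\partial_as=2s(1-s)$ and $a\,\partial_ae=-s(1+e)$,
\begin{align*}
\partial_a\Phi_1&=3s(3-2s)P^{1/2}(1+B_1e), & \partial_c\Phi_1&=-2\sqrt s\,(3-2s)P^{1/2},\\
\partial_a\Phi_2&=3s(3-2s)(1+B_2e), & \partial_c\Phi_2&=-2\sqrt s\,(3-2s).
\end{align*}
Put $\lambda^\circ=\frac4{27}\Phi_a^3/\Phi_c^2$. It equals $\lambda_1$, $\lambda_2$, $1$ and $0$ on the branches $\Phi_1$, $\Phi_2$, $3a-2c$ and $0$, respectively. Where $\lambda^\circ>0$, put $\rho=-3\Phi_c/(2\Phi_a)$. Then
\begin{equation}\label{eq:square}
\pi=(\lambda-\lambda^\circ)\frac{u^3}{v^2}+\lambda^\circ\,\frac{(u-\rho v)^2(u+2\rho v)}{v^2}.
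\end{equation}

\emph{Step 2: the main inequality.} Let $a\ge b>0$, $\delta=1-s\in(0,\frac12]$ and $e_*=\frac{3\delta}{4(3-2\delta)}\le\frac3{16}$. The number $\lambda_1(b,a,c)$ vanishes for $e\ge e_*$. We claim that
\begin{equation}\label{ineq:key}
\lambda_1(b,a,c)+\lambda_2(a,b,c)\le1\quad\text{for }e\le e_*,\text{ with equality only at }e=0 .
\end{equation}
Let $\xi=e/(2e_*)\le\frac12$. Since $c\ge a$, we have $e\ge\sqrt{1-\delta}-1\ge-\delta/(2-\delta)$, and so $\xi\ge-1$. With $\lambda_0=\delta^2(3-2\delta)$, we have $1-\lambda_0=(1-\delta)^2(1+2\delta)$ and
\[
\lambda_1(b,a,c)=\lambda_0\sqrt{1-2\xi}\,(1+\beta\xi)^3,\qquad \lambda_2(a,b,c)=(1-\lambda_0)(1+\theta\xi)^3,
\]
where
\[
1-3\beta=\frac{9(1-\delta)(1-2\delta)}{(3-2\delta)^2}\in[0,1],\qquad
\theta=\frac{3\delta^2(1-2\delta)}{(1-\delta)(1+2\delta)(3-2\delta)}\in\Big[0,\frac1{18}\Big].
\]
These satisfy $3\theta(1-\lambda_0)=(1-3\beta)\lambda_0$. Therefore
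\[
\frac{\lambda_1+\lambda_2-1}{\lambda_0}=\sqrt{1-2\xi}\,(1+\beta\xi)^3-1+(1-3\beta)\Big(\xi+\theta\xi^2+\frac{\theta^2\xi^3}3\Big).
\]
On $[-1,\frac12]$ we have $\sqrt{1-2\xi}\le1-\xi-\xi^2/4$ and $(1+\beta\xi)^3\ge\frac8{27}$. Also,
\[
(1-\xi)(1+\beta\xi)^3=1-(1-3\beta)\xi-\xi^2\big[3\beta(1-\beta)+\beta^2(3-\beta)\xi+\beta^3\xi^2\big],
\]
and the bracket is at least $3\beta-6\beta^2\ge0$. Hence $(\lambda_1+\lambda_2-1)/\lambda_0\le(\frac1{17}-\frac2{27})\xi^2$, which proves \eqref{ineq:key}. In particular, $0\le\lambda\le1$.

\emph{Step 3: $\lambda\ge\lambda^\circ$.} This is clear if $a<b$ or $b=0$. Let $a\ge b>0$ and $\sigma=\sqrt s$. Then
\[
\Phi_2-(3a-2c)=2r(1-\sigma)(2\sigma^2+2\sigma-1)(e_1-e),\qquad
e_1=\frac{\delta(2+\sigma)}{2(1+\sigma)(2\sigma^2+2\sigma-1)}.
\]
We have $e_*\le e_1\le\frac{\delta}{3(1-2\delta)}$. The first inequality reduces to $\sigma+4\sigma^2+2\sigma^3\le7$. The second follows from $2\sigma^2+2\sigma-1\ge3-4\delta$.

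If $3a-2c$ is active, then $e_*\le e\le\frac32\sigma-1$. For $s\le0.55$ this is impossible, because then $\frac32\sigma-1<0.12<e_*$. Hence $s>0.55$, $c\le2r$ and $\lambda=1$.

If $\Phi_2$ is active, then $e\le\min(e_1,\frac12)$. For $e\le e_*$, we use \eqref{ineq:key}. For $e_*<e\le e_1$, we have $3B_2e\le2\delta^2\le\lambda_0$, so $\lambda_2\le(1-\lambda_0)\rme^{\lambda_0}<1$. In both cases $\lambda_2\le1-\lambda_1(b,a,c)$, strictly if $e\ne0$. It remains to compare $\lambda_2$ with $\frac12+10x$, where $x=s-\frac12$, and only $x<0.05$ matters. There $B_2\le2x$, so
\[
\lambda_2\le(\tfrac12+\tfrac32x)(1+x)^3\le\tfrac12+4x .
\]
Thus $\lambda\ge\lambda^\circ$, and (ii) follows from \eqref{eq:square}.

In $\mathcal W$ we have $\frac12<s<0.55$. The strict inequalities above show that $\lambda-\lambda^\circ$ is bounded below on compact subsets of $\mathcal W\cap\{e\ne0\}$. Near $e=0$, the only active branch is $\Phi_2$, and $\rho=s^{-1/2}(1+B_2e)^{-1}$. This gives (iv).

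The bounds in (i) follow from Step 1, since $P\le3$ for $a\le b$ by Step 2. At $a=b$, the branch $3a-2c$ is not active, and $\Phi_1\ge(\Phi_2)_+$ because $(1-\frac23u)_+^{3/2}\ge(1-u)_+$.

\emph{Step 4: proof of (iii).} We may assume that $c=1$, $d\le10^{-2}$ and $a',b'>0$. If $b'<a$, the sum is at most $1+\lambda_1(b',a,1)-\lambda_1(b,a',1)$. Now
\[
\lambda_1=s^{3/2}(3-2s)(1+B_1e)^3\big(s-\tfrac43(3-2s)e\big)_+^{1/2}.
\]
This vanishes for $r\le\frac23$, while $\sqrt s$ and $e$ are Lipschitz for $r\ge\frac12$. The difference is therefore at most $C(b+d)^2\sqrt d$. The case $a'<b$ is symmetric.

In the remaining case, $|a-b|\le d$ and both terms are at most $\frac12+Cd$. A term can exceed $\frac12$ only if its $r$ is at least $\frac12$, and then $\min(a,b)\ge\frac14$.
\end{proof}

\subsection{The convolution inequality}

\begin{proof}[Proof of Theorem \ref{thm:H}]
Let $W=\int w>0$. By Lemma \ref{lem:cal}(iii) with $d=0$ and symmetry,
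\[
\int\frac{g*g}{w^2}\ \ge\ 2\int g(y)\int\lambda\big(\tau(x),\tau(y),\tau(x+y)\big)\frac{w(x)^3}{w(x+y)^2}\,\rmd x\,\rmd y .
\]
Fix $y$ with $0<\tau(y)<W$, which holds for $g$-almost every $y$. By (ii), the inner integrand is at least $\Phi_aw(x)+\Phi_cw(x+y)$. By (i), this is almost everywhere the derivative of
\[
x\mapsto\Phi(\tau(x),\tau(y),\tau(x+y)),
\]
which is absolutely continuous apart from at most one downward jump. This function vanishes at $x=0$. For large $x$ it is at least $3\tau(x)-2\tau(x+y)$, which tends to $W$. So the inner integral is at least $W$, and \eqref{ineq:conv} follows.

For the second claim, apply the chain rule in time to $(f_t(x)+\eps)^{1/3}$ and let $\eps\downarrow0$. Monotone convergence handles the gain term, and dominated convergence handles the loss term. We obtain
\[
H(f_{t_2})\ge H(f_{t_1})+\frac13\int_{t_1}^{t_2}\Big(\int\frac{g_t*g_t}{g_t^{2/3}}-2\int g_t\int g_t^{1/3}\Big)\rmd t\ge H(f_{t_1}).\qedhere
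\]
\end{proof}

\begin{remark}
For $g\propto x^{-3/2}$, we have $e=0$, $\lambda=\lambda^\circ$ and $w(x)=\rho\,w(x+y)$. Thus the two weights add up to $1$ and the production density $\pi$ vanishes identically.
\end{remark}

\section{The flux to infinity}\label{sec:flux}

From now on Assumption \ref{ass} holds, and constants may depend on $\omega$. For $p>0$, define
\[
\phi_t(p)=\int(1-\rme^{-px})\,g_t(\rmd x),\qquad m_t(p)=\int\frac{1-\rme^{-px}}p\,f_t(\rmd x).
\]
By \eqref{eq:weak}, $\partial_tm_t(p)=-\phi_t(p)^2/p$. Since $m_t(p)\uparrow M(t)$ as $p\downarrow0$, the mass is nonincreasing and right-continuous. We define the flux measure by $\cJ((t_1,t_2])=M(t_1)-M(t_2)$, and we denote by $J$ the density of its absolutely continuous part.

The quantity $\Theta_t(p)=M(t)-m_t(p)$ is comparable to $\int x\min(1,px)f_t(\rmd x)$, and
\begin{equation}\label{eq:balance}
\Theta_{t_2}(p)-\Theta_{t_1}(p)=\int_{t_1}^{t_2}\frac{\phi_t(p)^2}p\,\rmd t-\cJ((t_1,t_2]).
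\end{equation}

The measures $A\mapsto\theta L^\gamma f_{t_0+\theta t}(LA)$ form a solution for any $\theta,L>0$. We call it $f$ \emph{in the units} $(t_0,\theta,L)$. This change of units multiplies masses by $\theta L^\kappa$.

\subsection{Strategy of the proof}

\begin{itemize}
\item[1.] We show that mass which gels leaves a definite amount of mass at the sizes it has crossed, and that $\cJ$ cannot vanish to infinite order after $\Tg$.
\item[2.] We average $f$ over a fixed length. The mass left at smaller sizes prevents this average from concentrating.
\item[3.] We prove the H-theorem for the average. Entropy leaves at infinity at a rate bounded by $CJ^{2/3}$.
\item[4.] Steps 1 and 2 bound the production from below. With Step 3, this gives a reverse H\"older inequality for $\cJ$, and Theorem \ref{thm:ac} follows.
\item[5.] In Section \ref{sec:KZ}, we rescale around a Lebesgue point of the production and identify the limit.
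\end{itemize}

\subsection{Flux estimates}

\begin{lemma}\label{lem:upper}
For all $t\ge0$ and $s,p>0$,
\[
\Theta_t(p)\le\cJ((t,t+s])+\frac{Cp^\kappa}s,\qquad \phi_t(p)\le Cp^{1-\omega}\Big(\cJ((t,t+s])+\frac{p^\kappa}s\Big).
\]
\end{lemma}

\begin{proof}
For $t'\in[t,t+s]$, put
\[
X(t')=M(t')-m_t(p),\qquad Y(t')=\int_0^p\big(m_{t'}(q)-m_t(p)\big)_+\,q^{\kappa/2-1}\,\rmd q .
\]
The first claim is $X(t+s)\le Cp^\kappa/s$, so we may assume $X>0$. The integrand of $Y$ is positive on an interval $(0,q_*)$ with $q_*\le p$. We have
\[
|\partial_qm|\le q^{-2}\int\min(1,q^2x^2)f(\rmd x)\le Cq^{\omega-2}\phi(q).
\]
By the Cauchy--Schwarz inequality,
\[
X^2=\Big(\int_0^{q_*}|\partial_qm|\,\rmd q\Big)^2\le Cp^{\kappa/2}\int_0^{q_*}\phi(q)^2q^{\kappa/2-2}\,\rmd q=-Cp^{\kappa/2}\,Y' .
\]
Since $Y\le Cp^{\kappa/2}X$, it follows that $Y(t+s/2)\le Cp^{3\kappa/2}/s$. Integrating once more and using that $X$ is nonincreasing, we get $sX(t+s)^2\le Cp^{2\kappa}/s$.

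The mass above size $\ell$ is at most $C\Theta_t(1/\ell)$. The second claim follows by splitting $\int\min(1,px)x^\omega f_t(\rmd x)$ into $\{x>1/p\}$ and dyadic shells below $1/p$. The sum converges because $\omega-\kappa=1-\omega>0$.
\end{proof}

\begin{lemma}\label{lem:persist}
If $\int_{t_1}^{t_2}\phi_t(1)\,\rmd t\le N$, then $\int x^2\rme^{-x/2}f_{t_2}(\rmd x)\ge C_N^{-1}\int x^2\rme^{-x}f_{t_1}(\rmd x)$.
\end{lemma}

\begin{proof}
Let $p(t)=1-\frac1{2N}\int_{t_1}^t\phi_{t'}(1)\,\rmd t'\in[\frac12,1]$. Using $(x+y)^2\ge x^2+y^2$ in \eqref{eq:weak}, we find
\[
\frac{\rmd}{\rmd t}\int x^2\rme^{-p(t)x}f_t\ge\phi_t(1)\int\Big(\frac x{2N}-2x^\omega\Big)x^2\rme^{-p(t)x}f_t\ge-C_N\,\phi_t(1)\int x^2\rme^{-p(t)x}f_t .\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:wake}
Let $f$ be defined on $[-2,2]$, with $\cJ((-1,1])\ge1$ and $\cJ((-2,2])\le\Lambda$. There is $C_*=C_*(\Lambda)\ge1$ such that
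\[
\int_{[1/C_*,C_*]}xf_t(\rmd x)\ge\frac1{C_*}\qquad\text{for all }t\in[-1,1].
\]
\end{lemma}

\begin{proof}
Constants here depend on $\Lambda$. For $t\le1$ and $\ell\le1$, Lemma \ref{lem:upper} bounds the mass above $\ell$ by $C\ell^{-\kappa}$. Hence
\begin{equation}\label{ineq:small}
\int_{(0,\ell]}x^{1+\omega}f_t(\rmd x)\le C\ell^{1-\omega},\qquad\int_{(0,\ell]}x^2f_t(\rmd x)\le C\ell^{1-\kappa}.
\end{equation}
Thus $\phi_t(1)\le C\ell^{1-\omega}+C\ell^{\omega-1}\Theta_t(1)$. Optimizing in $\ell$ gives $\phi_t(1)^2\le C\Theta_t(1)$. By \eqref{eq:balance} and Gronwall's lemma, $\cJ((t,1])\le C\Theta_t(1)$. So $\Theta_t(1)\ge1/C$ on $[-2,-1]$.

Let $1/s$ be a large integer, and choose $t'\in[-2,-1]$ with $\cJ((t',t'+s])\le\Lambda s$. By Lemma \ref{lem:upper}, $\Theta_{t'}(p)\le\Lambda s+Cp^\kappa/s$. Taking first $s$ and then $p$ small, we see that sizes above $1/p$ contribute at most half of $\Theta_{t'}(1)$. Therefore $\int x^2\rme^{-x}f_{t'}\ge1/C$.

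Lemma \ref{lem:persist} now gives $\int x^2\rme^{-x/2}f_t\ge1/C$ on $[-1,1]$. Very small sizes contribute little to this integral by \eqref{ineq:small}. Very large sizes contribute little because $\Theta_t(1)\le C$.
\end{proof}

\begin{lemma}\label{lem:order}
There is $D=D(\omega)\ge1$ such that $\limsup_{s\to0}s^{-D}\cJ((t_*-s,t_*])=\infty$ for every $t_*>\Tg$.
\end{lemma}

\begin{proof}
Let $D\ge16$ and $\mu(t)=\cJ((t,t_*])$. If the claim fails, then $(\frac t{t_*-t})^D\mu(t)$ is bounded on $(0,t_*)$. It is not identically zero, by the right-continuity of $M$. Choose $t_1$ at which it is at least half of its supremum, and let $d=\min(t_1,t_*-t_1)$. For $|t-t_1|\le d/2$, the derivative of $\log\frac t{t_*-t}$ lies in $[\frac1{2d},\frac4d]$.

Pass to the units $(t_1,4d/D,L)$, with $L$ chosen so that $\mu(0)=2$. Then
\[
t_*\ge D/4,\qquad\mu(-2)\le4\rme^{32},\qquad\mu(t)\le4\rme^{-2t}\quad\text{on }[0,D/8].
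\]
In particular, $\cJ((-1,1])\ge1$. Lemma \ref{lem:wake} gives $\int x^2\rme^{-x}f_0\ge1/C$, with $C$ independent of $D$. By Lemma \ref{lem:upper},
\[
\phi_t(1)+\Theta_t(1)\le C(\rme^{-2t}+1/D)\quad\text{on }[0,D/8].
\]
Lemma \ref{lem:persist} therefore applies with $N$ independent of $D$. It yields $1/C\le\Theta_{D/8}(1)\le C(\rme^{-D/4}+1/D)$, which is false for large $D$.
\end{proof}

\subsection{Entropy estimates}

Fix $0<8h\le R$. Let $f^+,g^+$ be the restrictions of $f,g$ to $(R,\infty)$, and let $g^-=g-g^+$ and $G=g^+(\R_*)$. Define
\[
F(z)=\frac{f^+((z-h,z])}h,\qquad\Gamma(z)=\frac{g^+((z-h,z])}h,\qquad U(z)=z^\omega F(z).
\]
These functions vanish for $z\le R$, and $(1-h/z)U\le\Gamma\le U$. We also put
\[
w=U^{1/3},\qquad\tau(z)=\int_0^zw,\qquad d=h\sup w .
\]
Discarding the term $g^-*g^-$ in \eqref{eq:weak} gives
\[
\partial_tF\ge g^+*\Gamma-2G\,\Gamma+2\int[\Gamma(\cdot-y)-\Gamma]\,g^-(\rmd y).
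\]
Let $0<q<1$, and let $\psi\colon\R\to[0,1]$ be nonincreasing, Lipschitz, and zero for large arguments. As in the proof of Theorem \ref{thm:H}, we have, after integration in time,
\begin{equation}\label{ineq:evol}
\frac{\rmd}{\rmd t}\int\frac{\psi\,U^q}{q\,z^{\omega}}\,\rmd z\ge\int\psi\,U^{q-1}(g^+*\Gamma)-2G\int\psi\,U^q+2\int I(y)\,g^-(\rmd y),
\end{equation}
where $I(y)=\int\psi\,U^{q-1}[\Gamma(\cdot-y)-\Gamma]\,\rmd z$.

\begin{lemma}\label{lem:shift}
For $0<y\le R$ and $v=U^{q/2}$, with constants depending on $q$,
\[
I(y)\ge\eps\int\psi\,|v(\cdot-y)-v|^2-C\int[\psi-\psi(\cdot+y)]\,U^q-C\min(y,h)\int\psi(z-h)\frac{U^q}z\,\rmd z .
\]
\end{lemma}

\begin{proof}
Put $y'=\min(y,h)$ and $\vartheta(z)=(1-2h/z)^\omega$. For $z>R$,
\begin{equation}\label{ineq:point}
\Gamma(z-y)-\Gamma(z)\ge\vartheta(z)[U(z-y)-U(z)]-2z^{\omega-1}f^+((z-y',z]).
\end{equation}
If $y\le h$, this follows by writing the left side as $h^{-1}[g^+((z-h-y,z-h])-g^+((z-y,z])]$ and bounding $x^\omega$ by $(z-2h)^\omega$ from below and by $z^\omega$ from above. If $y>h$, it follows from $\Gamma(z)\le U(z)$ and $\Gamma(z-y)\ge\vartheta(z)U(z-y)$. The latter holds because $z-y\ge z/2$ whenever $U(z-y)>0$.

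Multiply \eqref{ineq:point} by $\psi U^{q-1}$ and use $t-1\ge(t^q-1)/q+\eps(t^{q/2}-1)^2$ for $t\ge0$. Since $\vartheta\ge\frac34$ is increasing, a change of variables gives the first two terms of the claim.

If $y'>h/2$, the last term follows from $f^+((z-y',z])\le hF(z)$. If $y'\le h/2$, use the cells $Z_i=(ih/2,(i+1)h/2]$. For $x\in Z_i$ and $x\le z<x+y'$, we have $hF(z)\ge f^+(Z_i\cap(0,x])$. Hence
\[
\int_{Z_i}f^+(\rmd x)\int_x^{x+y'}F^{q-1}\,\rmd z\le\frac{y'}q\,h^{1-q}f^+(Z_i)^q\le\frac{2y'}q\int_{Z_{i+1}}F^q\,\rmd z .
\]
Inserting the weight $\psi(z)z^{\omega q-1}$ and summing over $i$ finishes the proof.
\end{proof}

We fix the exponents $\nu=\frac{1-\omega}2$, $q_0=1-\frac\nu2$ and $p_0=\frac{q_0}{1-\nu}>1$.

\begin{lemma}\label{lem:smooth}
Let $N\ge1$ and $1/N\le R\le N$. Suppose that, for all $t\in[0,1]$,
\begin{equation}\label{ineq:jumps}
\phi_t(1)\le N,\qquad\int_{(0,l]}y^2g_t(\rmd y)\ge\frac{l^{2-\nu}}N\quad\text{whenever }Nh\le l\le\frac1N .
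\end{equation}
Then $\int_0^1\|U_t\|_{L^{p_0}(0,N)}^{q_0}\,\rmd t\le C_N$, uniformly in $h$.
\end{lemma}

\begin{proof}
Take $q=q_0$ and $\psi=\eta^2$, where $\eta$ equals $1$ up to $\frac32N$ and decreases linearly to $0$ at $2N$. The quantities $G$, $\int y\,g^-(\rmd y)$ and $\int_0^{4N}U^q$ are bounded by $C_N$. Dropping the gain term in \eqref{ineq:evol} and using Lemma \ref{lem:shift}, we obtain
\[
\int_0^1\!\int\|(\eta v)(\cdot-y)-\eta v\|_{L^2}^2\,g_t^-(\rmd y)\,\rmd t\le C_N .
\]
By \eqref{ineq:jumps}, $\int(1-\cos\xi y)\,g^-(\rmd y)\ge|\xi|^\nu/(4N)$ for $N\le|\xi|\le1/(Nh)$. Let $\mathsf K\ge0$ be the Fej\'er kernel with Fourier transform $(1-Nh|\xi|)_+$. The theorems of Plancherel and Sobolev give
\[
\int_0^1\|\mathsf K*(\eta v)\|_{L^{2/(1-\nu)}}^2\,\rmd t\le C\int_0^1\|\mathsf K*(\eta v)\|_{H^{\nu/2}}^2\,\rmd t\le C_N .
\]
One half of the interval $(z-h,z]$ carries at least half of its $f^+$-measure. So $F\ge F(z)/2$ on an interval of length $h/2$ with endpoint $z$. Since $\mathsf K\ge\eps/(Nh)$ on $[-h,h]$, it follows that $v\le C_N\,\mathsf K*(\eta v)$ on $(0,N)$.
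\end{proof}

We now define the entropy, the two production terms, and the amplitude at size $\ell$:
\begin{gather*}
S=3\int z^{-\omega}w\,\rmd z,\qquad\cP^-=\iint\big|\sqrt{w(z-y)}-\sqrt{w(z)}\big|^2\,\rmd z\,g^-(\rmd y),\\
\cP^+=\int_{\{\tau(y)>C_1d\}}\int_0^\infty\pi\big(\tau(x),\tau(y),\tau(x+y);w(x),w(x+y)\big)\,\rmd x\,g^+(\rmd y),\\
V_t(\ell)=\sqrt\ell\,\phi_t(1/\ell).
\end{gather*}
Here $C_1=1+16C_0^2$. In the units $(t_0,\theta,L)$, with $h$ and $R$ divided by $L$, the quantities $S$ and $\int\cP^\pm\rmd t$ are multiplied by $(\theta L^{2\kappa})^{1/3}$.

For $\ell\in\{R,2R,4R,\dots\}$, H\"older's inequality and $\sup U\le2G/h$ give
\begin{equation}\label{ineq:shell}
g([\ell/2,\infty))\le\frac{CV(\ell)}{\sqrt\ell},\qquad\int_\ell^{2\ell}w\le C\sqrt\ell\,V(\ell)^{1/3},\qquad d\le Ch^{2/3}R^{-1/6}V(R)^{1/3}.
\end{equation}
Below, sums over $\ell$ run over these dyadic values. In particular, $S\le C\sum_\ell\ell^{-\kappa/2}V(\ell)^{1/3}$.

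\begin{proposition}\label{prop:entropy}
For $0\le t_1<t_2$, with $C$ depending only on $\omega$,
\[
\int_{t_1}^{t_2}(\cP^-_t+\cP^+_t)\,\rmd t\le CS_{t_2}+C\Big(\frac hR\Big)^{1/3}\sup_{\ell\ge h}\int_{t_1}^{t_2}V_t(\ell)^{4/3}\,\rmd t+C\int_{t_1}^{t_2}J^{2/3}\,\rmd t .
\]
\end{proposition}

\begin{proof}
Use \eqref{ineq:evol} with $q=\frac13$, where $\psi$ equals $1$ up to a large dyadic $L$ and decreases linearly to $0$ at $2L$.

\emph{Step 1: the gain term.} This term equals
\[
\frac1h\int_0^h\iint\frac{\psi}{w^2}(x+y+\xi)\,g^+(\rmd x)\,g^+(\rmd y)\,\rmd\xi .
\]
Let $\epsilon(x,y)=\min\{1,C_0(\tau(y)+d)\sqrt d\,\tau(x+y)^{-3/2}\}$ and $c=\tau(x+y+\xi)$. By Lemma \ref{lem:cal}(iii),
\[
\big(1-\epsilon(x+\xi,y)\big)\lambda\big(\tau(x+\xi),\tau(y),c\big)+\big(1-\epsilon(y+\xi,x)\big)\lambda\big(\tau(y+\xi),\tau(x),c\big)\le1 .
\]
By symmetry and $\Gamma\ge(1-h/z)U$, the gain term is at least
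\[
2\iint\psi(x+y)\,\vartheta\,\lambda\,\frac{w(x)^3}{w(x+y)^2}\,\rmd x\,g^+(\rmd y),\qquad\vartheta=(1-\epsilon)\Big(1-\frac h{\max(x,R)}\Big).
\]
Here $\lambda$, and below $\Phi$ and $\pi$, are evaluated at $(\tau(x),\tau(y),\tau(x+y))$. Since $\Phi_c\le0\le\Phi_a\le C$,
\begin{equation}\label{ineq:split}
\vartheta\lambda\frac{w(x)^3}{w(x+y)^2}\ge\vartheta\pi+\big[\Phi_aw(x)+\Phi_cw(x+y)\big]-C\Big(\epsilon+\frac hx\Big)w(x).
\end{equation}
Moreover, $\vartheta\ge\frac14$ where $\tau(y)>C_1d$.

\emph{Step 2: the outflow.} Integrate the bracket in \eqref{ineq:split} by parts, using Lemma \ref{lem:cal}(i), and subtract the loss term. For each $y$, the result is at least
\[
\frac1L\int_L^{2L}\big[\Phi(\tau(z-y),\tau(y),\tau(z))-\tau(z)\big]\,\rmd z\ge-C\min\Big(1,\frac yL\Big)\tau(2L).
\]
Here we used $\Phi\ge3a-2c$ for $y\le L/2$, and $\Phi\ge0$ otherwise. The second term in Lemma \ref{lem:shift} obeys the same bound. By \eqref{ineq:shell} and Young's inequality, the total outflow is at most
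\[
C\tau(2L)\phi(1/L)\le C\sum_{\ell\le L}(\ell/L)^{1/2}\big(V(\ell)^{4/3}+V(L)^{4/3}\big).
\]
By \eqref{eq:balance}, $\int_IV_t(\ell)^2\,\rmd t\to\cJ(I)$ as $\ell\to\infty$ for every bounded interval $I=(t,t']$. For a partition $(I_i)$ of $(t_1,t_2]$, H\"older's inequality therefore gives
\[
\limsup_{\ell\to\infty}\int_{t_1}^{t_2}V_t(\ell)^{4/3}\,\rmd t\le\sum_i|I_i|\Big(\frac{\cJ(I_i)}{|I_i|}\Big)^{2/3}.
\]
Along dyadic partitions, the averages $\cJ(I_i)/|I_i|$ are bounded in $L^1$ and converge almost everywhere to $J$. So the right side tends to $\int J^{2/3}$. This bounds the time-integrated outflow as $L\to\infty$.

\emph{Step 3: the errors.} The term $h/x$ in \eqref{ineq:split} and the last term in Lemma \ref{lem:shift} together contribute at most
\[
C\int\min(y,h)\,g(\rmd y)\int\frac wz\,\rmd z\le C\sqrt h\,V(h)\sum_\ell\ell^{-1/2}V(\ell)^{1/3}.
\]
Next, with $b=\tau(y)$ and the substitution $a=\tau(x)$,
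\[
\int\epsilon(x,y)w(x)\,\rmd x\le\int_0^\infty\min\Big\{1,\frac{C_0(b+d)\sqrt d}{\max(a,b)^{3/2}}\Big\}\,\rmd a\le C\sqrt{d(b+d)} .
\]
By \eqref{ineq:shell}, the integral of this against $g^+(\rmd y)$ is at most
\[
Ch^{1/3}R^{-1/12}V(R)^{1/6}\sum_\ell\ell^{-1/2}V(\ell)\Big(\sum_{\ell'\le\ell}\sqrt{\ell'}\,V(\ell')^{1/3}\Big)^{1/2}.
\]
By H\"older's inequality in time, the two errors integrate to at most $C(h/R)^{1/2}$ and $C(h/R)^{1/3}$ times $\sup_{\ell\ge h}\int V(\ell)^{4/3}\rmd t$. We discard the entropy at $t_1$ and let $L\to\infty$. The production terms converge monotonically.
\end{proof}

\subsection{The flux is absolutely continuous}

For an interval $I$, let $7I$ be the concentric interval that is seven times as long.

\begin{proposition}\label{prop:RH}
Let $I=(t_1,t_2]$ satisfy $7I\subset\R_*$ and $0<\cJ(7I)\le\Lambda\cJ(I)$. Then
\[
\int_{7I}J^{2/3}\,\rmd t\ge C_\Lambda^{-1}\,|I|^{1/3}\cJ(I)^{2/3}.
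\]
\end{proposition}

\begin{proof}
By scaling, we may take $I=(0,1]$ and $\cJ(I)=1$. Constants depend on $\Lambda$, but not on the large integer $n$ fixed below. For $t\in I$ and $j\ge-1$, put
\[
\mu_j(t)=\cJ((t-2^{-j},t+2^{-j}]),\qquad\ell_j(t)=(2^{-j}\mu_j(t))^{-1/\kappa}.
\]
Then $\ell_0\le1$ and $\ell_{j+1}\ge2\ell_j$.

\emph{Step 1: good times.} Splitting $I$ into intervals of length $2^{-i}$ shows that
\[
\int_I\frac{\mu_j}{\mu_i}\,\rmd\cJ\le C2^{i-j}\quad\text{for }0\le j\le i .
\]
Sum these bounds with the weights $4^{j-i}(n-i+1)^{-2}$ and apply Markov's inequality. We find $\Lambda_1$ and a set $E\subset I$ with $\cJ(E)\ge\frac12$ on which
\begin{equation}\label{ineq:good}
\mu_j\le\Lambda_1(n-i+1)^2\,4^{i-j}\mu_i,\qquad0\le j\le i\le n .
\end{equation}
Fix $t\in E$, and call $j$ \emph{doubling} if $\mu_{j-1}\le\Lambda_2\mu_j$, where $\Lambda_2=\max(8,4\Lambda_1,\Lambda)$. Both $0$ and $n$ are doubling. Given $i<n$, let $j$ be the largest doubling index with $j\le i$. Then $\mu_j\ge8^{i-j}\mu_i$, so \eqref{ineq:good} gives $2^{i-j}\le\Lambda_1(n-i+1)^2$. Consequently,
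\begin{equation}\label{ineq:gap}
\ell_{i+1}/\ell_j\le C(n-i+1)^{10/\kappa}.
\end{equation}

\emph{Step 2: production near a good time.} Take $h=1$ and work in the units $(t,2^{-n},\ell_n)$. Then $h$ becomes $1/\ell_n$, and $\phi(1)\le C$ on $[0,1]$ by Lemma \ref{lem:upper}. Let $l_j=\ell_j/\ell_n$ and $C_*=C_*(\Lambda_2)$. Apply Lemma \ref{lem:wake} at each doubling index $j$. Since $\mu_j\ge\mu_n$, the mass in $[l_j/C_*,C_*l_j]$ is at least $1/C_*$ at all times in $[0,1]$.

Let $N$ be large and $N/\ell_n\le l\le1/N$. Let $i$ be the largest index with $C_*l_i\le l$. It exists, and $1\le n-i\le C\log(1/l)$. By \eqref{ineq:gap}, some doubling $j$ satisfies $l\log^{-10/\kappa}(1/l)/C\le l_j\le l/C_*$. Thus
\[
\int_{(0,l]}y^2g(\rmd y)\ge l_j^{1+\omega}/C\ge l^{2-\nu}/N,
\]
because $1+\omega=2-2\nu$. So \eqref{ineq:jumps} holds for a fixed large $N$.

Suppose that, in these units,
\begin{equation}\label{ineq:R}
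2^{-1-1/\kappa}/C_*\le R\le1/(2C_*).
\end{equation}
The index $j=n$ gives $\int_0^NU\ge1/C$. By Lemma \ref{lem:smooth}, $\|U\|_{L^{p_0}(0,N)}\le C$ for at least half of the times in $[0,1]$. At those times, $\int_0^Nw\ge1/C$ by interpolation.

By \eqref{ineq:jumps} with $l=1/N$ and the bound $\int_{(0,y_0]}y^2g\le Cy_0$, there is a fixed $y_0>0$ with $g^-([y_0,R])\ge1/C$. For $y\ge y_0$, telescoping in steps of length $y$ gives
\[
\int_0^Nw\le(1+N/y_0)^2\int\big|\sqrt{w(z-y)}-\sqrt{w(z)}\big|^2\,\rmd z .
\]
Hence $\int_0^1\cP^-\ge1/C$. In the original units, this reads
\begin{equation}\label{ineq:inject}
\int_t^{t+2^{-n}}\cP^-\ge2^{-n/3}\mu_n(t)^{2/3}/C .
\end{equation}

\emph{Step 3: summation.} On $E$ we have $4^{-n}/\Lambda_1\le\mu_n\le\Lambda$. So there is $\mu$ such that $E'=E\cap\{\mu\le\mu_n<2\mu\}$ has $\cJ(E')\ge1/(Cn)$. The single choice
\[
R=(2^{1-n}\mu)^{-1/\kappa}/(2C_*)\ge2^{n/\kappa}/C
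\]
satisfies \eqref{ineq:R} for every $t\in E'$. A maximal $2^{-n}$-separated subset of $E'$ has at least $1/(Cn\mu)$ points. Summing \eqref{ineq:inject} over them gives $\int_0^2\cP^-\ge2^{-n/3}/(Cn)$.

By \eqref{eq:balance} and Lemma \ref{lem:upper}, $\int_0^3V_t(\ell)^2\,\rmd t\le C$ for all $\ell\ge1$. Thus there is $t'\in[2,3]$ with $S_{t'}\le CR^{-\kappa/2}$. Proposition \ref{prop:entropy} on $[0,t']$ yields
\[
\frac{2^{-n/3}}{Cn}\le C2^{-n/2}+C2^{-n/(3\kappa)}+C\int_0^3J^{2/3}\,\rmd t .
\]
Since $\kappa<1$, we conclude by fixing $n$ large in terms of $\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ac}]
Let $t>0$ and $I_s=(t-s,t+s]$. Suppose that $\limsup_{s\to0}s^{-D}\cJ(I_s)=\infty$. Then $0<\cJ(7I_s)\le7^D\cJ(I_s)$ along a sequence $s\to0$. Along this sequence, Proposition \ref{prop:RH} and H\"older's inequality give
\begin{equation}\label{ineq:density}
\Big(\frac{|7I_s\cap\{J>0\}|}{|7I_s|}\Big)^{1/3}\Big(\frac{\int_{7I_s}J\,\rmd t}{\cJ(7I_s)}\Big)^{2/3}\ge\frac1C .
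\end{equation}
Both factors are at most $1$. At almost every point with respect to the singular part of $\cJ$, we have $\cJ(I_s)/s\to\infty$ and the second factor tends to zero. Hence there is no singular part.

By Lemma \ref{lem:order}, \eqref{ineq:density} also holds at every $t>\Tg$. So no such $t$ is a density point of $\{J=0\}$.
\end{proof}

\section{Convergence to the constant flux solution}\label{sec:KZ}

We first identify the states with no entropy production. Let $\cP^+_\ell$ be the part of $\cP^+$ that comes from $y>\ell$.

\begin{proposition}\label{prop:rigid}
Let $g_n\to g$ vaguely on $\R_*$, with $g_n((\ell,2\ell])\le C\ell^{-\omega}$ for $\ell\le1$. Let $U_n,w_n,\tau_n,d_n$ and $\cP^{+,n}$ be formed from $g_n$ with parameters $h_n,R_n\to0$. Suppose that $d_n\to0$, that $U_n$ is bounded in $L^{p_0}_{\mathrm{loc}}(\R_*)$, and that $\cP^{+,n}_\ell\to0$ for every $\ell>0$. Then $g=Ax^{-3/2}\rmd x$ for some $A\ge0$.
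\end{proposition}

\begin{proof}
The measure $g$ has a density, and $U_n\rightharpoonup g$ in $L^{p_0}_{\mathrm{loc}}$. Also, $\tau_n(z)\le Cz^{(2-\omega)/3}$ for $z\le1$. Along a subsequence, $\tau_n\to\tau$ locally uniformly on $[0,\infty)$ and $w_n\rightharpoonup\tau'$ in $L^3_{\mathrm{loc}}$. By convexity, $(\tau')^3\le g$. By uniform integrability, $g=0$ almost everywhere on $\{\tau'=0\}$. So $g$ and $\rmd\tau$ have the same support $Z$, which we may assume to be nonempty.

\emph{Step 1.} Let $\varphi=\tau^2$. We claim that
\begin{equation}\label{eq:pyth}
\varphi(x+y)=\varphi(x)+\varphi(y)\quad\text{if }x,y\in Z\text{ and }\tau(y)<\tau(x)<1.1\,\tau(y).
\end{equation}
If this fails at $(x,y)$, Lemma \ref{lem:cal}(iv) applies on a product neighbourhood $O\times O'$ of this point for large $n$. By H\"older's inequality, for $y'\in O'$,
\[
\int_O\pi\,\rmd x'\ge\eps\Big(\int_Ow_n\Big)^3\Big(\int_{O+y'}w_n\Big)^{-2}\ge\frac1C .
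\]
Since $\liminf g_n(O')>0$, this contradicts $\cP^{+,n}_\ell\to0$.

\emph{Step 2.} Each $y\in Z$ with $\tau(y)>0$ is a limit of points of $Z$ at which $\tau$ differs from $\tau(y)$. Hence \eqref{eq:pyth} gives $\varphi(2y)=2\varphi(y)$ and $2y\in Z$. In particular, $Z$ is unbounded.

Suppose that $(y_1,y_2)$ is a gap of $Z$ with endpoints in $Z$. Then $\varphi=2\varphi(y_1)$ on $[2y_1,2y_2]$. Take $y\in Z$ slightly below $y_1$ with $\varphi(y)<\varphi(y_1)$. Then $y+y_2\in[2y_1,2y_2]$, but \eqref{eq:pyth} gives $\varphi(y+y_2)<2\varphi(y_1)$. This is a contradiction, so $Z$ is a half line.

On this half line, $\varphi(x)+\varphi(y)=\varphi(x+y)=2\varphi(\frac{x+y}2)$ for nearby $x,y$. So $\varphi$ is affine there, and it is linear because $\varphi(2y)=2\varphi(y)$. As $\varphi(\inf Z)=0$, we conclude that $\tau$ is a positive multiple of $\sqrt x$ on $\R_*$.

\emph{Step 3.} On compact subsets of the sector $\{y<x<1.2\,y\}$, we now have $e\to0$ and $\rho\to\sqrt{(x+y)/x}$ uniformly. Lemma \ref{lem:cal}(iv) and the Cauchy--Schwarz inequality give
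\[
\iint|w_n(x)-\rho\,w_n(x+y)|\,\rmd x\,g_n(\rmd y)\to0
\]
on such sets. Since $w_n$ is bounded in $L^{3p_0}_{\mathrm{loc}}$, interpolation gives the same convergence for $|U_n(x)-\rho^3U_n(x+y)|$.

Put $u=x^{3/2}g$. Passing to the limit against test functions, we get $u(x)=u(x+y)$ for $\rmd x\,g(\rmd y)$-almost every point of the sector. Since $g\ge(\tau')^3>0$, this holds Lebesgue almost everywhere in the sector. Hence $u$ is constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:KZ}]
By Theorem \ref{thm:ac}, $\cJ=J\,\rmd t$ with $J=-M'$. Take $h=1$ and $R=8$. By \eqref{eq:balance} and \eqref{ineq:shell}, $S_t<\infty$ for almost every $t$. Proposition \ref{prop:entropy} then shows that $\cP^+$ is locally integrable in time.

Let $t_0>0$ be a Lebesgue point of $J$ and of every $\cP^+_\ell$, $\ell\in\mathbb N$, with $\cP^+(t_0)<\infty$. Almost every time has these properties. Put $J_0=J(t_0)$. If $J_0=0$, Lemma \ref{lem:upper} gives $\Theta_{t_0}(p)=o(p^{\kappa/2})$, which proves both claims.

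Assume $J_0>0$, and allow constants to depend on $f$ and $t_0$. Given $L_n\to\infty$, let $f^n$ be $f$ in the units $(t_0,L_n^{-\kappa/2},L_n)$. Then $\cJ^n\to J_0\,\rmd t$ in total variation on bounded intervals.

\emph{Step 1: compactness.} By Lemma \ref{lem:upper},
\[
\sup_{n,\ t\in[0,1]}\Theta^n_t(p)\le Cp^\kappa\quad(p\ge1),\qquad\limsup_{n\to\infty}\sup_{t\in[0,1]}\Theta^n_t(p)\le Cp^{\kappa/2}\quad(p>0).
\]
Thus \eqref{ineq:small} holds uniformly, the measures $x\min(1,x)f^n_t$ are tight on $\R_*$, and $\phi^n_t(p)$ is bounded for each $p$. By \eqref{eq:balance}, $\Theta^n_t(p)$ is equicontinuous in $t$. The function $\Theta_t$ determines $f_t$, because $\partial_p^2(p\Theta_t)$ is the Laplace transform of $x^2f_t$.

Along a subsequence, therefore, $f^n_t\to f^\infty_t$ vaguely for every $t\in[0,1]$, with convergence of $\Theta$ and $\phi$. The limit $\Theta^\infty_t(p)$ is continuous in $t$.

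\emph{Step 2: vanishing production.} The production rate $\cP^+$ is invariant under this change of units. For $\ell>0$ and $j\in\mathbb N$, it follows that
\[
\limsup_{n\to\infty}\int_0^1\cP^{+,n}_\ell\,\rmd t\le\cP^+_j(t_0).
\]
The right side tends to zero as $j\to\infty$. Also, $d$ is bounded near $t_0$ and is multiplied by $L_n^{-1/2}$, so $d_n\to0$.

For small $s$, we have $J_0s\le\cJ((t_0-s,t_0+s])\le3J_0s$. So Lemma \ref{lem:wake} applies on every small time scale. For $t\in[0,1]$ and $C/L_n\le l\le1/C$, it shows that $f^n_t$ has mass at least $1/C$ in $[l/C,l]$. Hence \eqref{ineq:jumps} holds with $h=1/L_n$, for every large $N$.

We apply Lemma \ref{lem:smooth} with $R=1/N$. For large $n$, the choice of $R$ does not affect $U^n$ on $(2/N,\infty)$, so
\[
\int_0^1\|U^n_t\|^{q_0}_{L^{p_0}(2/N,N)}\,\rmd t\le C_N .
\]
By Fatou's lemma, for almost every $t\in[0,1]$ there is a subsequence that satisfies all the hypotheses of Proposition \ref{prop:rigid}. Therefore $g^\infty_t=A(t)x^{-3/2}\rmd x$ for almost every $t$. By the continuity of $\Theta^\infty$, this holds for every $t\in[0,1]$.

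\emph{Step 3: the amplitude.} We have $\phi^\infty_t(p)=2\sqrt\pi A(t)\sqrt p$ and $\Theta^\infty_t(p)=c_\omega A(t)p^{\kappa/2}$, with $c_\omega>0$. In the limit, \eqref{eq:balance} becomes
\[
c_\omega\,p^{\kappa/2}\big(A(t)-A(0)\big)=\int_0^t\big(4\pi A(s)^2-J_0\big)\,\rmd s\qquad\text{for all }p>0 .
\]
Both sides must vanish, so $A\equiv\sqrt{J_0/4\pi}$. The limit does not depend on the sequence $(L_n)$. At $t=0$, this is \eqref{eq:law}. The statement about the mass above $L$ follows from the tightness in Step 1.
\end{proof}

\end{document}
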